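\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\newtheorem{obs}[equation]{Observation}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{ques}[equation]{Question}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}

\title{The Bollob\'as--Eldridge--Catlin conjecture\\ in a polynomial range of degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
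\maketitle

\begin{abstract}
\noindent
We show that there is an absolute constant $C$ such that, for all $\Delta\ge1$ and $n\ge(\Delta+1)^C$, every $n$-vertex graph with minimum degree at least $(\Delta n-1)/(\Delta+1)$ contains every $n$-vertex graph with maximum degree at most $\Delta$. The degree condition cannot be lowered. This proves the Bollob\'as--Eldridge--Catlin conjecture whenever one of the two maximum degrees is at most a small fixed power of $n$, improving a recent theorem of Lin and Yang~\cite{LY} in which one of them is a constant. We do not settle the case where both degrees exceed this power.

\medskip\noindent
The proof starts from a sorted-weights argument used by Letzter and Ranganathan~\cite{LR} for exact Dirac-type bounds, and replaces linear programming duality in it by a low-dimensional fixed point argument. It does not use the regularity or blow-up lemmas.
\end{abstract}

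\tableofcontents

\section{Introduction}

The theorems of Dirac and of Hajnal and Szemer\'edi~\cite{HS} each give the exact minimum degree that forces one particular spanning subgraph. It is natural to ask for a single condition that forces all spanning subgraphs of a given maximum degree. This question is usually phrased symmetrically. Two $n$-vertex graphs $H$ and $F$ \emph{pack} if $H$ is isomorphic to a subgraph of the complement of $F$. In the 1970s, Bollob\'as and Eldridge~\cite{BE} and Catlin~\cite{Cat} independently proposed the following answer.

\begin{conj}\label{conj:BEC}
Two $n$-vertex graphs $H$ and $F$ pack if $(\Delta(H)+1)(\Delta(F)+1)\le n+1$.
\end{conj}

When $H$ is a disjoint union of equal cliques, this is the Hajnal--Szemer\'edi theorem. Sauer and Spencer~\cite{SS} showed that $2\Delta(H)\Delta(F)<n$ suffices, and Kaul, Kostochka and Yu~\cite{KKY} that $(\Delta(H)+1)(\Delta(F)+1)\le 3n/5+1$ suffices when both degrees are at least $300$. In 2009 Kun~\cite{Kun} announced an asymptotic version for large degrees. An announcement of his for all large $n$ is also recorded in~\cite{LY}, but we know of no published proof of either statement.

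Exact results have needed one of two kinds of assumption. The first is that one graph is locally sparse. The conjecture holds when $H$ has degeneracy much smaller than $\Delta(H)$, by Bollob\'as, Kostochka and Nakprasit~\cite{BKN}, and when $H$ has bounded codegree and $\Delta(H)/\Delta(F)$ is large, by Cames van Batenburg and Kang~\cite{CK}. The second is that one maximum degree is a constant. The case $\Delta(H)=2$ is due to Aigner and Brandt~\cite{AB} and, for large $n$, Alon and Fischer~\cite{AF}. For large $n$, Csaba, Shokoufandeh and Szemer\'edi~\cite{CSS} proved the case $\Delta(H)=3$, and Csaba~\cite{Csa} dealt with bipartite $H$ of bounded degree. Very recently, Lin and Yang~\cite{LY} proved the conjecture for each fixed value of $\Delta(H)$ and all sufficiently large $n$.

Our main result allows both degrees to grow polynomially with $n$, and makes no structural assumption on either graph.

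\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $H$ and $F$ be $n$-vertex graphs with $(\Delta(H)+1)(\Delta(F)+1)\le n+1$. If $n\ge(\Delta(H)+1)^C$, then $H$ and $F$ pack.
\end{thm}

This implies the theorem of Lin and Yang, which we do not use. The constant $C$ given by the proof is large and we have not computed it. Conjecture~\ref{conj:BEC} remains open when both maximum degrees are at least about $n^{1/C}$.

We take our starting point from the work of Letzter and Ranganathan~\cite{LR} on Hamilton cycles in hypergraphs, which builds on ideas of Lang~\cite{Lang} and of Mycroft and Z\'arate-Guer\'en~\cite{MZ}. To find a perfect fractional matching slightly below the degree threshold, they sort the vertices by the dual weights given by Farkas' lemma and greedily build a light edge. Non-extremality supplies the small gain that makes up for the missing degree. They also express non-extremality as a condition on neighbourhoods, so that random subsets inherit it. We use both ideas directly when $H$ consists of cliques.

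For general $H$, for example an expander, there are no small pieces over which to average, and duality is not available. We keep the sorted greedy choice, but obtain the weights from Brouwer's fixed point theorem. The main difficulty is that one change in a greedy embedding may spread to exponentially many vertices in terms of $\Delta(H)$, so in our range we cannot show that the outcome is concentrated. We get around this by finding the fixed point for a single outcome, in a space whose dimension is much smaller than $n$.

\paragraph{Organisation of the paper.}
Section~\ref{sec:overview} shows that the bound is tight and reduces Theorem~\ref{thm:main} to a non-extremal and an extremal theorem. Section~\ref{sec:prelim} collects notation and standard tools. The non-extremal theorem is proved in Sections~\ref{sec:nonext} to~\ref{sec:almost}, and the extremal theorem in Sections~\ref{sec:ext} to~\ref{sec:build}. Open problems are in Section~\ref{sec:open}.

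\section{Overview}\label{sec:overview}

We think of $H$ as being embedded into the complement of $F$, and call the vertices of $F$ \emph{sites}. With $r=\Delta(H)+1$, the hypothesis of Conjecture~\ref{conj:BEC} says that $\Delta(F)<\floor{(n+1)/r}$.

\subsection{Extremal lower bound construction}

The following form of the standard example~\cite{BE} shows that this bound is tight for every $n$ in our range.

\begin{ex}
Let $s=\floor{(n+1)/r}\ge r$ and write $n=ar+\rho$ with $0\le\rho<r$. Let $H$ consist of $a$ copies of $K_r$ and one copy of $K_\rho$. If $\rho=r-1$, then $s=a+1$, and $H$ does not pack with any graph containing $K_{s+1}$. Otherwise $s=a$. Let $F$ consist of $\rho+1$ copies of $K_{s+1}$ and isolated sites. In a packing, each of these copies would receive a vertex of $K_\rho$, which is impossible. In both cases there is an $F$ with $\Delta(F)=s$ that does not pack with $H$.
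\end{ex}

\subsection{Proof of the main result using two key theorems}

\emph{All hierarchies in this paper are polynomial.} We write $\alpha\ll\beta$, where $\beta\le1/2$, to mean that the statement holds whenever $0<\alpha\le\beta^K$ for a sufficiently large absolute constant $K$. Longer hierarchies are read from right to left.

In a graph of maximum degree at most $r-1$, every copy of $K_r$ is a component. Our first theorem says that without such components there is room to spare.

\begin{thm}\label{thm:nonext}
Let $1/n\ll\gamma\ll1/r\le1/3$. Let $H$ and $F$ be $n$-vertex graphs with $\Delta(H)\le r-1$ and $\Delta(F)\le(1+\gamma)n/r$. If $H$ is $K_r$-free, then $H$ and $F$ pack.
\end{thm}

The second theorem covers graphs that resemble the example above, and uses the exact bound.

\begin{thm}\label{thm:ext}
Let $1/n\ll\gamma\ll1/r\le1/3$. Let $H$ and $F$ be $n$-vertex graphs with $\Delta(H)\le r-1$ and $\Delta(F)<\floor{(n+1)/r}$. If all but at most $\gamma n$ vertices of $H$ lie in copies of $K_r$, then $H$ and $F$ pack.
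\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r=\Delta(H)+1$ and $s=\floor{(n+1)/r}$. The case $r=1$ is trivial. If $r=2$, the complement of $F$ has a Hamilton path by Dirac's theorem, and hence contains $H$. So let $r\ge3$. As $C$ is large, we can choose $\gamma$ with $1/n\ll\gamma\ll1/r$. Let $H_0$ be obtained from $H$ by deleting all copies of $K_r$, and let $h=|H_0|$. By Theorem~\ref{thm:ext} we may assume that $h>\gamma n$.

The graph $F$ has $\floor{n/r}$ disjoint independent $r$-sets, which we call \emph{tiles}. Indeed, if $n=rs-1$ we apply the Hajnal--Szemer\'edi theorem (Theorem~\ref{thm:HS}) with $s$ colours. Otherwise $s=\floor{n/r}$, and we first set aside $n-rs$ sites. Let $R$ be the set of sites in no tile.

Choose $k=\floor{h/r}$ tiles uniformly at random, and let $F_0$ be the graph induced by these tiles and $R$. Since $h\equiv n\pmod r$, we have $|F_0|=h$. As $\Delta(F)\le\floor{n/r}$, each site has at most $k$ neighbours in the chosen tiles in expectation. By Hoeffding's inequality it has more than $(1+\gamma/2)k$ with probability at most $\exp(-\gamma^2k/(2r^2))<1/n$. So some choice has $\Delta(F_0)\le(1+\gamma/2)k+r\le(1+\gamma)h/r$. By Theorem~\ref{thm:nonext}, $H_0$ and $F_0$ pack. The remaining tiles receive the copies of $K_r$.
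\end{proof}

\subsection{Proof overviews}

For Theorem~\ref{thm:nonext}, suppose that the sites are ranked by priority. Embed the vertices of $H$ in a random order, each into one of the best sites compatible with its earlier neighbours. About $jn/r$ vertices have fewer than $j$ earlier neighbours, and all of these can use one of the best $jn/r$ sites. Since $H$ is $K_r$-free, we can do slightly better than this for every $j$. So every initial segment of the ranking attracts more vertices than it can hold. If the ranking gives priority to exactly those sites that are in little demand, almost every site must be filled. A small absorbing structure then completes the packing.

For Theorem~\ref{thm:ext}, we embed the few vertices outside copies of $K_r$ first, and must split the remaining sites into independent $r$-sets. The main obstructions are almost complete subgraphs of $F$ with about $n/r$ sites. We remove these without increasing the maximum degree, colour what is left using the sorted-weights argument, and put them back by perfect matchings.

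\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms are natural unless a base is shown, and $[k]=\{1,\dots,k\}$. For a vertex set $S$, we write $N(S)$ for the union of the neighbourhoods of its members, $N[S]=S\cup N(S)$, and $e(S)$ for the number of edges inside $S$. Adjacency between sites refers to $F$ unless stated otherwise.

A \emph{partial packing} is an injection $\phi$ from a subset of $V(H)$ to $V(F)$ that maps no edge of $H$ to an edge of $F$. It \emph{misses} the vertices outside its domain. An \emph{equitable $m$-colouring} is a partition into $m$ possibly empty independent sets whose sizes differ by at most one. We call $F$ \emph{$(\alpha,s)$-sparse} if $e(N(x))\le(1/2-\alpha)s^2$ for every site $x$.

\subsection{Preliminary results}

\begin{thm}[Hajnal and Szemer\'edi~\cite{HS}]\label{thm:HS}
Every graph with maximum degree less than $s$ has an equitable $s$-colouring.
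\end{thm}

We also use Brouwer's fixed point theorem and the following classical facts (see~\cite{LP} for those on matchings).
\begin{itemize}
\item An $n$-vertex graph with minimum degree at least $(n-1)/2$ has a Hamilton path (Dirac).
\item A bipartite graph with two parts of size $n$ and minimum degree at least $n/2$ has a perfect matching (Hall).
\item A graph with minimum degree at least $p$ and at least $2p$ vertices has a matching of size $p$.
\item A maximum matching of a graph $G$ leaves $\max_Z(o(G-Z)-|Z|)$ vertices uncovered, where $o$ counts odd components (Tutte--Berge).
\end{itemize}

The next observation is the analogue of \cite[Proposition~5.1]{LR}.

\begin{obs}\label{obs:sparse}
Let $1/s\ll\alpha$ and let $F$ be $(\alpha,s)$-sparse. Then every set of at least $(1-\alpha/10)s$ sites contains at least $\alpha s^2/10$ non-adjacent pairs.
\end{obs}

\begin{proof}
Suppose that a set $Y$ of $\ceil{(1-\alpha/10)s}$ sites contains fewer. Some $x\in Y$ has at most $\alpha s/4$ non-neighbours in $Y$, so $|N(x)\cap Y|\ge(1-2\alpha/5)s$. Hence
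\[
e(N(x))\ge\tfrac12(1-2\alpha/5)^2s^2-s-\alpha s^2/10>(1/2-\alpha)s^2. \qedhere
\]
\end{proof}

\subsection{Probabilistic tools}

We use the following standard inequalities (see~\cite{AS,Hoe}).
\begin{itemize}
\item (Chernoff) Suppose that $n$ events are revealed one at a time. If each has conditional probability at most $p$, then more than $2np$ occur with probability at most $e^{-np/3}$. If each has conditional probability at least $p$, then fewer than $np/2$ occur with probability at most $e^{-np/8}$.
\item (Hoeffding) A sum of $k$ samples, with or without replacement, from a list of numbers in $[0,c]$ exceeds its mean by $a$ with probability at most $\exp(-2a^2/(kc^2))$. The same holds for the lower tail.
\item (Azuma) A supermartingale with at most $k$ steps, each of size at most $c$, ends at least $a$ above its initial value with probability at most $\exp(-a^2/(8kc^2))$.
\item (McDiarmid) A function of $k$ independent variables, each of which affects it by at most $c$, falls $a$ below its mean with probability at most $\exp(-2a^2/(kc^2))$.
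\end{itemize}

\section{Non-extremal graphs}\label{sec:nonext}

\subsection{Proof sketch for Theorem~\ref{thm:nonext}}

\paragraph{Ordering.} We order $V(H)$ at random, as in the Caro--Wei bound for the independence number. Non-adjacent pairs in neighbourhoods give two small gains. They let us create extra vertices with no earlier neighbour. They also provide vertices with two earlier neighbours that choose their sites independently from the same set, and two such sites often exclude overlapping sets.

\paragraph{Priorities.} The \emph{demand} for a site measures how many vertices could use it but had to settle for a site of lower priority. Sites in little demand should get high priority, which in turn changes the demand. Every demand function is close to one from a small family, and members of this family can be told apart on a small set of sites. So we can look for a fixed point in low dimension. The embedding is not continuous in the priorities, but we arrange that only a few vertices jump at a time.

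\paragraph{Absorption.} In the spirit of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}, we first embed a few closed neighbourhoods so that their centres can later give up their sites and move to unused ones.

\subsection{Main lemmas and proof of Theorem~\ref{thm:nonext}}

Call $H$ \emph{saturated} if it is $K_r$-free, $\Delta(H)\le r-1$, and at most $r^2$ of its vertices have degree less than $r-1$. The second case of the next lemma is for use in Section~\ref{sec:key}.

\begin{lem}\label{lem:absorb}
Let $1/n\ll\eta\ll\gamma\ll\alpha\le1/r\le1/3$. Let $H$ and $F$ be $n$-vertex graphs with $\Delta(F)\le(1+\gamma)n/r$, and suppose that
\begin{enumerate}[\rm(i)]
\item $H$ is saturated, or
\item $H$ is a disjoint union of copies of $K_r$ and $F$ is $(\alpha,n/r)$-sparse.
\end{enumerate}
Then there is a partial packing $\phi_0$, whose domain is a union of closed neighbourhoods and has size at most $\gamma n$, with the following property. If $\phi_0$ extends to a partial packing that misses at most $\eta n$ vertices, then $H$ and $F$ pack.
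\end{lem}

\begin{lem}\label{lem:almost}
Let $1/n\ll\eta\le\gamma\ll1/r\le1/3$. Let $H$ and $F$ be $n$-vertex graphs, where $H$ is saturated and $\Delta(F)\le(1+\gamma)n/r$. Then every partial packing whose domain has size at most $\gamma n$ extends to one that misses at most $\eta n$ vertices.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:nonext}]
While two vertices of degree less than $r-1$ are at distance at least three in $H$, join them. This creates no triangle, so $H$ stays $K_r$-free. At the end, the vertices of degree less than $r-1$ lie in a ball of radius two, so $H$ is saturated. Choose $\eta$ with $1/n\ll\eta\ll\gamma$, apply Lemma~\ref{lem:absorb} with $\alpha=1/r$, and extend $\phi_0$ by Lemma~\ref{lem:almost}.
\end{proof}

\section{Finding an absorbing structure}

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Let $k=\floor{\gamma n/r}$ and $D=(1+2\gamma)n/r$, so that $|N[x]|\le D$ for each site $x$. Greedily choose $k$ vertices of $H$ of degree $r-1$ at pairwise distance at least four, and call them \emph{centres}. List the neighbours of a centre $u$ as $w_1,\dots,w_{r-1}$. In case (i), do so with $w_{r-2}$ and $w_{r-1}$ non-adjacent, which is possible as $H$ is $K_r$-free.

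Independently for each centre $u$, define a random map $\psi_u$ that sends $u$ to $y_0$ and $w_i$ to $y_i$, as follows. The sites $y_0$, $y_{r-2}$ and $y_{r-1}$ are chosen uniformly and independently from $V(F)$. For $i=1,\dots,r-3$ in turn, $y_i$ is chosen uniformly from $V(F)\setminus N[\{y_0,\dots,y_{i-1}\}]$. Given a set $S$ of at most $r-1$ sites and a site $z$, say that $u$ \emph{absorbs} $(S,z)$ if $\psi_u$ is a partial packing, $y_0\notin N(S)$, and $y_1,\dots,y_{r-1}\notin N(z)$.

We have $y_0\notin N(S)$ with probability at least $1/(2r)$. Given $y_0$, the sites $y_1,\dots,y_{r-3}$ all avoid $N(z)$ with probability at least
\[
\prod_{i=1}^{r-3}\Big(1-\frac{D}{n-iD}\Big)=\frac{n-(r-2)D}{n-D}\ge\frac1r.
\]
At least $n-(r-1)D\ge(1-\alpha/10)n/r$ sites lie outside $N[\{z,y_0,\dots,y_{r-3}\}]$. In case (i), any two of them will do for $y_{r-2}$ and $y_{r-1}$. In case (ii), any non-adjacent pair will do, and Observation~\ref{obs:sparse} provides at least $\alpha n^2/(10r^2)$ of these. So in both cases $u$ absorbs $(S,z)$ with probability at least $\xi:=\alpha/(20r^4)$.

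By Chernoff's bound, with probability greater than $1/2$ each of the at most $n^{r+1}$ pairs $(S,z)$ is absorbed by at least $\xi k/2$ centres. Each $y_i$ takes any given value with probability at most $r/n$. So the expected number of pairs of centres whose maps share a site is at most $k^2r^3/(2n)\le\gamma r^2k/2$. Fix an outcome in which every $(S,z)$ is absorbed by at least $\xi k/2$ centres and there are at most $\gamma r^2k$ such pairs. Discard the centres in these pairs and those for which $\psi_u$ is not a partial packing. The union $\phi_0$ of the remaining maps is a partial packing, and every $(S,z)$ is still absorbed by at least $\xi k/4\ge\eta n$ centres.

Now let $\phi$ extend $\phi_0$ and miss at most $\eta n$ vertices. Take a missed vertex $v$ and an unused site $z$, and let $S$ be the set of sites occupied by neighbours of $v$. Choose a centre $u$ that absorbs $(S,z)$ and has not yet been moved. Put $v$ on the site of $u$, and move $u$ to $z$. As $v\notin N[u]$, the result is a partial packing. Neighbours of centres never move, so we can repeat this until no vertex is missed.
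\end{proof}

\section{Ordering the vertices}

Let $W\subseteq V(H)$, and let $L_1,L_2,\dots$ be a partition of $V(H)\setminus W$ into independent sets, called \emph{layers}. The \emph{earlier neighbours} of $v\in L_i$ are its neighbours in $W\cup L_1\cup\dots\cup L_{i-1}$. Let $b(v)$ be their number, and let $n_j$ be the number of $v\notin W$ with $b(v)<j$. A \emph{$j$-cherry} is a path $uvu'$ in $H-W$ whose \emph{leaves} $u,u'$ lie in $L_1$ and satisfy $b(u)=b(u')=0$, and whose middle vertex has $b(v)=j$.

\begin{lem}\label{lem:order}
Let $1/n\ll\gamma\ll g\ll1/r\le1/3$, let $H$ be a saturated $n$-vertex graph, and let $|W|\le\gamma n$. Then there is a partition of $V(H)\setminus W$ into at most $10(r+\log n)$ layers and a family of disjoint cherries such that
\begin{enumerate}[\rm(S1)]
\item $n_1\ge n/r+2gn$,
\item $n_j\ge jn/r-4gn$ for $2\le j\le r-1$, and
\item the family contains at least $n/(30r^7)$ $j$-cherries for each $2\le j\le r-1$.
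\end{enumerate}
\end{lem}

\begin{proof}
Greedily choose a set $Z$ of at least $n/(2r^4)$ vertices at pairwise distance at least five, such that every vertex of $N[Z]$ has degree $r-1$. For each $v\in Z$, fix non-adjacent neighbours $u,u'$ of $v$. Since $u$ has at most $r-2$ neighbours in $N[v]$, we can also fix a neighbour $w\notin N[v]$ of $u$.

Give the vertices of $H$ independent uniform labels from $[0,1]$, and direct each edge towards the larger label. The in-degree of a vertex of degree $d$ is uniform on $\{0,\dots,d\}$. For $v\in Z$ and $2\le j\le r-1$, consider these events.
\begin{itemize}
\item $E_j(v)$: the two smallest labels in $N[\{u,v,u'\}]$ are those of $u$ and $u'$, and $v$ has in-degree $j$.
\item $E_1(v)$: the three smallest labels in $N[v]\cup\{w\}$ are those of $w,u,v$, in this order.
\end{itemize}
The first has probability at least $\binom{3r}{2}^{-1}(r-2)^{-1}$ and the second at least $(r+1)^{-3}$. Both bounds are at least $1/(5r^3)$. The events at one vertex $v$ are mutually exclusive, and events at different vertices are independent.

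Let $k=6r+2\ceil{\log_2n}$. The expected number of directed paths with $k$ edges is at most $nr^k/k!\le1/n$. By the inequalities of Chernoff and McDiarmid, we can therefore fix labels such that there is no such path and, for each $j\in[r-1]$, at least $jn/r-gn/2$ vertices have in-degree less than $j$ and $E_j(v)$ holds for at least $n/(20r^7)$ vertices $v\in Z$.

If $E_1(v)$ holds, then $u$ is the only in-neighbour of $v$, and $u$ is not a source. Reverse the edge $uv$ for $\ceil{3gn}$ such vertices $v$. Each reversal creates a new source, destroys none, and increases just one in-degree. The orientation is still acyclic, and its paths have at most $k+1$ edges.

Let $L_i$ consist of the vertices $v\notin W$ for which the longest directed path in $H-W$ ending at $v$ has $i$ vertices. For $v\notin N[W]$, the value $b(v)$ is the in-degree of $v$. Since $|N[W]|\le r\gamma n\le gn/4$, properties (S1) and (S2) follow. For (S3), take the paths $uvu'$ that avoid $N[W]$ and for which $E_j(v)$ holds.
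\end{proof}

\section{A fixed point lemma}\label{sec:fixed}

A \emph{procedure} consists of \emph{steps} $1,\dots,N$, divided into \emph{rounds} $1,\dots,T$, and a \emph{rule} $f_i$ for each step. The rule $f_i$ takes a point of $\bR^m$ and a list of outcomes for the steps in earlier rounds, and returns an outcome for step $i$. We make no continuity assumption on the rules. Instead, we let the steps read the input on staggered grids, much like the bricks in Lebesgue's covering of a cube.

Fix $0<\delta<1$ and let $\eps_t=\delta(3N)^{-t}$. For a step $i$ in round $t$, let $\Gamma_i=\{\eps_t(a+i/N):a\in\mathbb Z\}$. For $z\in\bR^m$, obtain $\pi_i(z)$ by rounding each coordinate of $z$ down to $\Gamma_i$. By induction on the rounds, define for all $z\in\bR^m$
\[
\omega_i(z)=f_i\Big(\pi_i(z),\ \big(\omega_j(\pi_i(z))\big)_{j\text{ in an earlier round}}\Big).
\]
We call $\omega(z)=(\omega_i(z))_{i\in[N]}$ the \emph{run at $z$}, and the second argument of $f_i$ the \emph{history seen by $i$}. Note that $\omega_i(z)$ depends on $z$ only through $\pi_i(z)$, and that $\|\pi_i(z)-z\|_\infty\le\eps_t\le\delta$.

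\begin{lem}\label{lem:fixed}
Every procedure has the following properties.
\begin{enumerate}[\rm(i)]
\item For each $z$ there is a set $E(z)$ of at most $mT$ steps such that the history seen by any step agrees with $\omega(z)$ outside $E(z)$.
\item As $z$ ranges over $[0,1]^m$, the tuple $(\pi_i(z))_{i\in[N]}$ takes at most $(3N/\eps_T)^m$ values.
\item Let $G$ map lists of $N$ outcomes to $[0,1]^m$, so that changing one outcome changes each coordinate by at most $c$. Then some $z\in[0,1]^m$ satisfies $\|G(\omega(z))-z\|_\infty\le cmT$.
\end{enumerate}
\end{lem}

\begin{proof}
Put a step $j$ of round $t$ into $E(z)$ if some coordinate of $z$ is within $\eps_{t+1}$ of $\Gamma_j$. The grids of two steps in round $t$ are at least $\eps_t/N=3\eps_{t+1}$ apart. So each coordinate contributes at most one step from each round, and $|E(z)|\le mT$. If $j\notin E(z)$ is in round $t$ and $\|z'-z\|_\infty\le\eps_{t+1}$, then $\pi_j(z')=\pi_j(z)$ and so $\omega_j(z')=\omega_j(z)$. Taking $z'=\pi_i(z)$, for a step $i$ in a later round, gives (i).

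The grids together cut $[0,1]$ into at most $3N/\eps_T$ intervals, which gives (ii).

For (iii), let $\bar G(z)$ be the average of $G(\omega(z'))$ over the cube $\|z'-z\|_\infty\le\eps_{T+1}$. This is a continuous map from $[0,1]^m$ to itself, so it has a fixed point $z$. For each $z'$ in the cube, $\omega(z')$ agrees with $\omega(z)$ outside $E(z)$. Hence $\|\bar G(z)-G(\omega(z))\|_\infty\le cmT$.
\end{proof}

\section{Proof of Lemma~\ref{lem:almost}}\label{sec:almost}

Choose parameters with
\[
1/n\ll\delta\ll\kappa\ll\tau\ll\sigma\ll\eta\le\gamma\ll g\ll1/r,
\]
and put $\Lambda=\ceil{10/g}$ and $D=\floor{(1+\gamma)n/r}$. Let $\phi_0$ be the given partial packing, let $W$ be its domain, and let $V'=V(H)\setminus W$. Take layers and cherries from Lemma~\ref{lem:order}.

The two leaves of each cherry together form one step, and every other vertex of $V'$ is a step on its own. Let $N$ be the number of steps. Split each layer into rounds of at most $\delta n$ vertices without splitting a step, and order the rounds consistently with the layers. This can be done with $T\le10(r+\log n)+2/\delta$ rounds.

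\subsection{Demand functions}

A \emph{request} is a pair $(S,\ell)$, where $S$ is a set of at most $r-1$ sites and $\ell\in\{0,\dots,\Lambda\}$. The \emph{demand function} $d$ of a non-empty list of requests is defined as follows. For $0\le\lambda\le\Lambda$ and a site $x$, let $d_\lambda(x)$ be the proportion of requests in the list with $x\notin N(S)$ and $\ell\le\lambda-3$. Put
\[
\tau_\lambda=(2-\lambda/\Lambda)\tau\qquad\text{and}\qquad A_\lambda(d)=\{x:d_\lambda(x)\le\tau_\lambda\}.
\]
As $d_\lambda(x)$ is non-decreasing in $\lambda$, we have $V(F)=A_0(d)=A_1(d)=A_2(d)\supseteq\dots\supseteq A_\Lambda(d)$. Sites deeper in this chain will have higher priority. Since $\tau/\Lambda\ge7\delta$, any two demand functions $d,d'$ satisfy
\begin{equation}\label{eq:shift}
x\in A_\lambda(d),\ \ \lambda\ge1\ \text{ and }\ \max_{\lambda'}|d_{\lambda'}(x)-d'_{\lambda'}(x)|\le7\delta\quad\Longrightarrow\quad x\in A_{\lambda-1}(d').
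\end{equation}

Let $\cN$ be the set of demand functions of lists of length $k=\ceil{2\delta^{-2}\log n}$, so $|\cN|\le n^{(r+1)k}$. Every demand function is within $\delta$, in all coordinates, of a member of $\cN$. To see this, sample $k$ requests from its list and apply Hoeffding's inequality. (This is the familiar sparsification argument used, for instance, in~\cite{LMM}.) For $d,d'\in\cN$, let
\[
M(d,d')=\{x:|d_\lambda(x)-d'_\lambda(x)|>6\delta\text{ for some }\lambda\}.
\]
Fix a set $X$ of at most $\ceil{3\delta^{-1}\log|\cN|}$ sites that meets every $M(d,d')$ of size greater than $\delta n$. A random choice works with positive probability. Let $m=(\Lambda+1)|X|$, and write $d|_X\in[0,1]^m$ for the restriction of $d$ to $X$. As $1/n\ll\delta$, we have
\begin{equation}\label{eq:small}
\log|\cN|,\ m,\ T\le(\delta^{-1}\log n)^6\le n^{1/10}.
\end{equation}

\subsection{The procedure}

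Give each $v\in V'$ a linear order $\prec_v$ of the sites, to be chosen below. The outcome of a step will specify, for each of its vertices $v$, a request $(S_v,\ell_v)$ and, if $\ell_v\ge1$, a site $x_v$ that $v$ \emph{picks}. Given a point $z'\in\bR^m$ and a history, the rule for $v$ is as follows.
\begin{enumerate}
\item Let $d^v\in\cN$ minimise $\|d^v|_X-z'\|_\infty$, with ties broken by a fixed order on $\cN$.
\item Let $U_v$ be the set of sites that are neither used by $\phi_0$ nor picked in the history. Let $S_v$ be the set of sites given to the earlier neighbours of $v$ by $\phi_0$ or by the history.
\item Let $\ell_v$ be the largest $\lambda\in[\Lambda]$ for which $(A_\lambda(d^v)\cap U_v)\setminus N(S_v)$ has at least $\kappa n$ elements, and let $x_v$ be the first element of this set under $\prec_v$. If there is no such $\lambda$, let $\ell_v=0$.
\end{enumerate}
We define runs as in Section~\ref{sec:fixed}. Call a cherry \emph{good} in a run if the sites picked by its leaves have at most $2D-n/(3r^2)$ neighbours in total.

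\begin{claim}\label{claim:seeds}
The orders $\prec_v$ can be chosen so that the run at every $z\in[0,1]^m$ satisfies the following.
\begin{enumerate}[\rm(R1)]
\item For a fixed ordering of each round, at most $2\delta n/\kappa$ vertices pick a site that was picked by a previous vertex of the same round.
\item For each $d^*\in\cN$, at most $2\delta n/\kappa$ vertices $v$ have both $|M(d^v,d^*)|\le\delta n$ and $x_v\in M(d^v,d^*)$.
\item For each $2\le j\le r-1$, at least $n/(180r^8)$ of the $j$-cherries are good.
\end{enumerate}
\end{claim}

\begin{proof}
Choose the orders uniformly and independently, fix $z$, and reveal the orders one vertex at a time, round by round. The function $d^v$ is not random. The history seen by $v$ depends only on orders from earlier rounds. So, given the past, $v$ either picks nothing or picks a uniformly random element of a determined set of at least $\kappa n$ sites. The events counted in (R1) and (R2) thus have conditional probability at most $\delta/\kappa$.

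The leaves $u,u'$ of a cherry receive the same input, see the same history, and have $S_u=S_{u'}=\emptyset$. If they pick nothing, the cherry is good. Otherwise $x_u$ and $x_{u'}$ are independent and identically distributed, given the past. For each site $x$ fix a set $N'(x)\supseteq N(x)$ of exactly $D$ sites. By the Cauchy--Schwarz inequality,
\[
\bE|N'(x_u)\cap N'(x_{u'})|=\sum_y\bP[y\in N'(x_u)]^2\ge D^2/n.
\]
The intersection has size at most $D$. So it has size at least $D^2/(2n)\ge n/(3r^2)$ with probability at least $D/(2n)\ge1/(3r)$, and then the cherry is good.

By Chernoff's bound and (S3), each of the at most $|\cN|+r$ requirements fails with probability at most $e^{-\delta n/3}\le e^{-\sqrt n}$. By Lemma~\ref{lem:fixed}(ii) and \eqref{eq:small}, it is enough to consider $\exp(n^{1/3})$ values of $z$. A union bound completes the proof.
\end{proof}

\subsection{Analysis at the fixed point}

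Fix orders as in Claim~\ref{claim:seeds}. Let $G$ map a list of outcomes to the restriction to $X$ of the demand function of its requests $(S_v,\ell_v)_{v\in V'}$. Changing one outcome changes each coordinate by at most $2/|V'|$. By Lemma~\ref{lem:fixed}(iii) and \eqref{eq:small}, there is $z\in[0,1]^m$ such that the demand function $d$ of the run at $z$ satisfies $\|d|_X-z\|_\infty\le\delta$. From now on we consider only this run, and write $A_\lambda=A_\lambda(d)$.

Choose $d^*\in\cN$ within $\delta$ of $d$. The input of every step is within $3\delta$ of $d^*|_X$. So $d^v|_X$ is within $6\delta$ of $d^*|_X$ for every $v$, which means that $M_v:=M(d^v,d^*)$ avoids $X$. Hence $|M_v|\le\delta n$. By \eqref{eq:shift}, for every $\lambda\in[\Lambda]$,
\begin{equation}\label{eq:sandwich}
A_\lambda\setminus M_v\subseteq A_{\lambda-1}(d^v)\qquad\text{and}\qquad A_\lambda(d^v)\setminus M_v\subseteq A_{\lambda-1}.
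\end{equation}

\emph{Discard} the vertices in the steps of $E(z)$ and those counted in (R1). There are at most $3\delta n/\kappa$ of these. Extend $\phi_0$ to a map $\phi$ by setting $\phi(v)=x_v$ for every other $v\in V'$ with $\ell_v\ge1$. Rounds are independent sets, and by Lemma~\ref{lem:fixed}(i) every vertex sees the true picks of all undiscarded vertices in earlier rounds. So $\phi$ is a partial packing. Let $U$ be the set of sites it does not use. We must show that $|U|\le\eta n$.

\begin{claim}\label{claim:top}
We have $|U\setminus A_\Lambda|\le2\kappa n/\tau$.
\end{claim}

\begin{proof}
For $x\in U\setminus A_\Lambda$, let $\lambda$ be largest with $x\in A_\lambda$. Then $d_{\lambda+1}(x)>\tau$. So more than $\tau|V'|$ vertices $v$ satisfy $x\notin N(S_v)$ and $\ell_v\le\lambda-2$. We say that these vertices \emph{want} $x$.

If $v$ wants $x$, then $x\in A_{\ell_v+2}$, so by \eqref{eq:sandwich} either $x\in M_v$ or $x\in A_{\ell_v+1}(d^v)$. A site of $U\setminus U_v$ was picked by a discarded vertex, either in our run or in the part of the history seen by $v$ that belongs to $E(z)$. So $|U\setminus U_v|\le4\delta n/\kappa$. By the maximality of $\ell_v$, the vertex $v$ therefore wants at most $\kappa n+\delta n+4\delta n/\kappa\le2\kappa n$ sites of $U\setminus A_\Lambda$. The claim follows by double counting.
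\end{proof}

For a real number $a$, say that $v\in V'$ is \emph{$a$-served} if $|N(S_v)|\le(a-\sigma)n$.

\begin{claim}\label{claim:served}
For each $a\ge\sigma$, either every vertex of $V'$ is $a$-served or at least $(a+g)n$ of them are.
\end{claim}

\begin{proof}
Let $j\ge1$ be the integer with $(j-1)D\le(a-\sigma)n<jD$. As $|S_v|\le b(v)$, every $v$ with $b(v)<j$ is $a$-served. If $j\ge r$, this is every vertex. So let $j\le r-1$, and note that $a\le j/r+\gamma+\sigma\le j/r+g$. If $j=1$ we are done by (S1), and if $j\ge2$ and $a\le j/r-5g$ we are done by (S2).

In the remaining case, $(a-\sigma)n\ge jD-n/(3r^2)$. So the middle vertex of a good $j$-cherry is also $a$-served, provided the step formed by its leaves is not in $E(z)$. By (S2) and (R3), the number of $a$-served vertices is at least
\[
jn/r-4gn+n/(180r^8)-mT\ge jn/r+2gn\ge(a+g)n. \qedhere
\]
\end{proof}

\begin{claim}\label{claim:fill}
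Let $3\le\lambda\le\Lambda$ and $|A_\lambda|=an$. Then $\phi$ maps all but at most $3\tau n/\sigma$ of the $a$-served vertices into $A_{\lambda-3}$.
\end{claim}

\begin{proof}
An $a$-served vertex $v$ has $|A_\lambda\setminus N(S_v)|\ge\sigma n$. If $\ell_v\le\lambda-3$, it contributes at least $\sigma n/|V'|$ to the sum $\sum_{x\in A_\lambda}d_\lambda(x)$, which is at most $2\tau n$. So there are at most $2\tau n/\sigma$ such vertices. Every other $a$-served vertex has $\ell_v\ge\lambda-2\ge1$, and picks a site of $A_{\ell_v}(d^v)\subseteq A_{\lambda-3}\cup M_v$, using \eqref{eq:sandwich}. By (R2), at most $5\delta n/\kappa$ of these vertices are discarded or pick a site of $M_v$.
\end{proof}

If $|A_\Lambda|<\sigma n$, then Claim~\ref{claim:top} gives $|U|\le\sigma n+2\kappa n/\tau\le\eta n$. So suppose that $|A_\Lambda|\ge\sigma n$. If for some $\lambda\ge3$ every vertex is $(|A_\lambda|/n)$-served, then $\phi$ misses at most $3\tau n/\sigma\le\eta n$ vertices by Claim~\ref{claim:fill}. Otherwise, as $\phi$ is injective, Claims~\ref{claim:served} and~\ref{claim:fill} give $|A_{\lambda-3}|\ge|A_\lambda|+gn/2$ for all $3\le\lambda\le\Lambda$. This is impossible, since $\Lambda\ge10/g$. The proof of Lemma~\ref{lem:almost} is complete. \qed

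\section{Extremal graphs}\label{sec:ext}

We now turn to Theorem~\ref{thm:ext}. Here $H$ consists of a small graph $H_0$ and $m$ copies of $K_r$, where $m$ is only slightly smaller than $s=\floor{(n+1)/r}$. Once $H_0$ is embedded, we need an equitable $m$-colouring of the remaining sites, whose degrees may be slightly too large for Theorem~\ref{thm:HS}. In Section~\ref{sec:key} we show that this does not matter in a sparse graph, apart from one parity obstruction.

In Section~\ref{sec:structure} we split $F$ into almost complete \emph{blocks} of size about $s$ and a sparse remainder. Some sites interact badly with the blocks. We cannot cover them separately, as this could disturb the remainder by more than its sparsity can tolerate. Instead we record the constraints they impose as extra edges in the remainder, paid for by their edges to the blocks. In Section~\ref{sec:build} we embed $H_0$, colour the remainder, and add the blocks to the colour classes.

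\section{Key lemmas}\label{sec:key}

\subsection{Perfect fractional tilings}

The proof of the next lemma adapts the argument of \cite[Section~7]{LR}.

\begin{lem}\label{lem:frac}
Let $1/n\ll\gamma\ll\alpha\le1/r\le1/3$. Let $F$ be an $(\alpha,n/r)$-sparse $n$-vertex graph with $\Delta(F)\le(1+\gamma)n/r$. Then there is a random independent $r$-set that contains each site with probability exactly $r/n$.
\end{lem}

\begin{proof}
Let $s=n/r$ and $\beta=\alpha/10$. If the lemma fails, then by Farkas' lemma there are real weights on the sites such that every independent $r$-set has weight greater than $1/s$ times the total weight. Number the sites $1,\dots,n$ so that their weights satisfy $y_1\le\dots\le y_n$.

Build an independent set $T_0$ greedily, each time adding the first site that is not in or adjacent to the current set. The $i$th site added has number at most $k_i$, where $k_1=1$ and $k_i=(i-1+3\gamma r)s<n$ for $2\le i\le r$.

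For $j\in[r-1]$, build $T_j$ in the same way, except that its $j$th and $(j+1)$st sites are chosen together, as a non-adjacent pair among the first $\ceil{(1-\beta)s}$ available sites. Such a pair exists by Observation~\ref{obs:sparse}, and both its sites have number at most $(j-\beta/2)s$. For other $i$, the $i$th site of $T_j$ still has number at most $k_i$. Let $T=T_j$ with probability $\beta/2$ for each $j\in[r-1]$, and let $T=T_0$ otherwise.

We claim that $\bE|T\cap[k]|\ge k/s$ for every $k\in[n]$. Let $j$ be largest with $k_j\le k$. If $j=r$, then $T\subseteq[k]$. Otherwise $k/s<j+3\gamma r$, and $|T_i\cap[k]|\ge j$ for all $i\ne j$. If $k/s\ge j-\beta/2$, then $|T_j\cap[k]|\ge j+1$, so the expectation is at least $j+\beta/2\ge k/s$. If not, then $|T_j\cap[k]|\ge j-1$, so the expectation is at least $j-\beta/2\ge k/s$. This proves the claim.

Summing by parts, the expected weight of $T$ is
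\[
ry_n-\sum_{k<n}(y_{k+1}-y_k)\,\bE|T\cap[k]|\le ry_n-\sum_{k<n}(y_{k+1}-y_k)\frac ks=\frac1s\sum_{k\le n}y_k,
\]
a contradiction.
\end{proof}

\subsection{Equitable colourings of sparse graphs}

\begin{lem}\label{lem:factor}
Under the assumptions of Lemma~\ref{lem:frac}, if $r$ divides $n$ then $V(F)$ has a partition into independent $r$-sets.
\end{lem}

\begin{proof}
Choose $\eta$ with $1/n\ll\eta\ll\gamma$. Let $H$ consist of $n/r$ copies of $K_r$, and take $\phi_0$ from Lemma~\ref{lem:absorb}(ii). Its domain is a union of components. Let $U_0$ be the set of unused sites. It is enough to cover all but $\eta n$ sites of $U_0$ by disjoint independent $r$-sets.

Call a set $U$ of sites \emph{balanced} if $F[U]$ is $(\alpha/4,|U|/r)$-sparse and has maximum degree at most $(1+4\gamma)|U|/r$. As long as $U_i$ is balanced and $|U_i|>\eta n$, obtain $U_{i+1}$ by removing a random independent $r$-set given by Lemma~\ref{lem:frac} for $F[U_i]$. For a site $x$, let
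\[
X_i=\frac{|N(x)\cap U_i|}{|U_i|}\qquad\text{and}\qquad Z_i=\frac{e(N(x)\cap U_i)}{|U_i|^2}.
\]
Then $X_0\le(1+3\gamma)/r$ and $Z_0\le(1/2-\alpha/2)/r^2$. The sequence $X_i$ is a martingale. The removed set is independent, so each edge of $F[U_i]$ survives with probability $1-2r/|U_i|\le(|U_{i+1}|/|U_i|)^2$. Hence $Z_i$ is a supermartingale.

Both sequences have steps of size at most $10r/(\eta n)$. By Azuma's inequality, with positive probability none of these $2n$ sequences ends more than $\gamma/r^2$ above its initial value. In this case the final set is balanced, so it has size at most $\eta n$.
\end{proof}

\begin{lem}\label{lem:matching}
Let $1/m\ll\gamma\ll\alpha$. Let $F$ be an $(\alpha,m)$-sparse graph on $N\le2m$ sites with $\Delta(F)\le(1+\gamma)m$. Then $F$ has an equitable $m$-colouring, unless $N=2m$ and its complement $\overline F$ consists of two odd components.
\end{lem}

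\begin{proof}
We may assume that $N>m$. We need a matching in $\overline F$ that leaves at most $k=2m-N$ sites uncovered. Suppose there is none. By the Tutte--Berge formula and parity, there is a set $Z$ such that $\overline F-Z$ has $c\ge|Z|+k+2$ odd components. One site from each forms a clique of $F$, so $c<(1-\alpha/10)m$ by Observation~\ref{obs:sparse}.

A site in a smallest component has at least $(N-|Z|)(1-1/c)\ge(2m-c)(1-1/c)$ neighbours in $F$. The last expression is concave in $c$, and exceeds $(1+\gamma)m$ at both $c=3$ and $c=(1-\alpha/10)m$. So $c=2$, $Z=\emptyset$ and $k=0$. A third component of $\overline F$ would give a site of degree at least $2N/3>(1+\gamma)m$.
\end{proof}

\begin{lem}\label{lem:equitable}
Let $1/m\ll\gamma\ll\alpha\le1/r\le1/3$. Let $F$ be an $(\alpha,m)$-sparse graph on $N\le rm$ sites with $\Delta(F)\le(1+\gamma)m$. If $N\ne2m$, then $F$ has an equitable $m$-colouring.
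\end{lem}

\begin{proof}
Write $N=bm+P$ with $0\le P<m$. By Lemma~\ref{lem:matching} we may assume that $b\ge2$. Choose $\beta$ with $\gamma\ll\beta\ll\alpha$.

If $P\ge\beta m$, add a disjoint clique on $m-P$ new sites. The resulting graph is $(\beta/2,m)$-sparse, so by Lemma~\ref{lem:factor} it splits into $m$ independent sets of size $b+1$. Each contains at most one new site, and we are done.

If $P<\beta m$, remove $P$ disjoint independent sets of size $b+1$, one at a time. To find such a set, choose $b-1$ of its sites greedily. At least $(1-\alpha/10)m$ sites remain available, and these contain a non-adjacent pair. With $m'=m-P$, the graph that remains has $bm'$ sites, is $(\alpha/2,m')$-sparse, and has maximum degree at most $(1+3\beta)m'$. If $b\ge3$, we apply Lemma~\ref{lem:factor} to it.

If $b=2$, then $P\ge1$. By Lemma~\ref{lem:matching}, we may assume that the complement of the remaining graph consists of two odd components $C_1,C_2$. All pairs between them are edges of $F$. So $|C_i|\ge(1-3\beta)m'$ and $\Delta(F[C_i])\le6\beta m'$ for $i=1,2$. Take one of the removed triples and keep two of its sites as a class. The third has a non-neighbour in $C_1\cup C_2$, say in $C_1$, and we make these two sites a class. Remove an independent triple from $C_2$. What is left of each $C_i$ has even size, and splits into non-adjacent pairs by Dirac's theorem.
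\end{proof}

\section{Structure of extremal graphs}\label{sec:structure}

For this section and the next, let $H$ and $F$ be as in Theorem~\ref{thm:ext}, and let $s=\floor{(n+1)/r}$. Choose $\eps$ with $\gamma\ll\eps\ll1/r$, and put
\[
\theta=\frac1{100r},\qquad\theta'=\frac{\theta}{10r},\qquad\mu=\eps^{2/3}.
\]
We start with a version of Reed's decomposition into dense and sparse parts~\cite{Reed}.

\begin{prop}\label{prop:blocks}
There is a partition of $V(F)$ into \emph{blocks} $A_1,\dots,A_q$, where $0\le q\le r$, and a set $B$, such that for each $j\in[q]$:
\begin{enumerate}[\rm(i)]
\item $(1-3\eps/\theta)s\le|A_j|\le(1+3\eps)s$,
\item each site in $A_j$ has at most $2\theta s$ neighbours outside $A_j$, and at most $3\eps s^2/\theta$ edges leave $A_j$,
\item each site outside $A_j$ has at least $\theta s/2$ non-neighbours in $A_j$.
\end{enumerate}
Moreover, $e(N(x))\le(1/2-\eps)s^2$ for every $x\in B$.
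\end{prop}

\begin{proof}
Call a site $x$ \emph{dense} if $K=N(x)$ has $e(K)>(1/2-\eps)s^2$. In this case $(1-2\eps)s\le|K|<s$, and $K$ contains at most $\eps s^2$ non-adjacent pairs. Also
\[
\sum_{y\in K}\big(s-|N(y)\cap K|\big)\le2\eps s^2,
\]
so at most $2\eps s^2$ edges leave $K$. Let $A(x)$ be the set of sites with at least $(1-\theta)s$ neighbours in $K$. Then $x\in A(x)$, $|A(x)\setminus K|\le3\eps s$ and $|K\setminus A(x)|\le2\eps s/\theta$. Properties (i)--(iii) for $A(x)$ follow directly from these bounds.

For as long as possible, choose a dense site $x_j$ outside the blocks defined so far, and let $A_j=A(x_j)$ and $K_j=N(x_j)$. Suppose that $A_i\cap A_j\ne\emptyset$ for some $i<j$. Then $|K_i\cap K_j|\ge(1-2\theta)s$. Since $x_j\notin A_i$, we also have $|K_j\setminus K_i|\ge\theta s/2$. So there are at least $\theta s^2/4$ pairs between $K_i\cap K_j$ and $K_j\setminus K_i$. Each is a non-adjacent pair in $K_j$ or an edge leaving $K_i$, and there are at most $3\eps s^2$ of these, a contradiction. So the blocks are disjoint, and $q\le r$ by (i). Let $B$ be the set of remaining sites.
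\end{proof}

Call a site \emph{heavy} if it has more than $\theta's$ neighbours in blocks that do not contain it, and \emph{light} otherwise. By (ii), at most $3r\eps s/(\theta\theta')$ sites are heavy.

Suppose that $|A_j|=s+p$ with $p>0$. Every site of $A_j$ has at least $p$ non-neighbours in $A_j$, so $A_j$ contains $p$ disjoint non-adjacent pairs. In each pair, call one site \emph{surplus} and the other its \emph{partner}. There are at most $3r\eps s$ surplus sites in all. So at most $\mu s$ sites are heavy, surplus or partners.

Let $A_j^*$ be $A_j$ without its surplus sites, so $|A_j^*|=\min\{|A_j|,s\}$. Let $B^*$ consist of $B$ and all surplus sites. A site of $B^*$ is \emph{special} if it is heavy or surplus. Obtain a graph $F^*$ from $F[B^*]$ by joining every two special sites, and joining each surplus site to all neighbours of its partner in $B^*$.

\begin{prop}\label{prop:star}
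The graph $F^*$ is $(\eps/2,s)$-sparse and has maximum degree less than $s$.
\end{prop}

\begin{proof}
In $F^*$, a surplus site has degree at most $4\theta s+\mu s\le5\theta s$, and a heavy site of $B$ has degree at most $s-\theta's+\mu s\le(1-\theta'/2)s$. Both conditions hold at these sites.

Let $y\in B$ be light. Each new edge at $y$ goes to a surplus site, and replaces an edge to the partner of that site. So the degree of $y$ has not increased. An edge of $F^*$ inside the $F^*$-neighbourhood of $y$ is an edge of $F[N(y)]$, or meets a surplus site, or joins two special sites. The number of such edges is therefore at most
\[
(1/2-\eps)s^2+3r\eps s\cdot5\theta s+\mu^2s^2\le(1/2-\eps/2)s^2. \qedhere
\]
\end{proof}

\section{Building the packing}\label{sec:build}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Let $H$ consist of $m$ copies of $K_r$ and a graph $H_0$ on $h\le\gamma n$ vertices. Put $t=s-m$ and $b=r-q$. Then $h=rt+(n-rs)$, where $-1\le n-rs\le r-2$. In particular, $0\le t\le2\gamma s$.

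\paragraph{Splitting $H_0$.}
Take an equitable $r$-colouring of $H_0$. Its classes have size at least $t$, except that one class has size $t-1$ if $n=rs-1$. Choose distinct classes $I_1,\dots,I_q$, avoiding this small class if $q<r$. If $q=r$ and $n=rs-1$, then some $j$ has $|A_j^*|\le s-1$, and we let the small class be $I_j$. Let $Y$ be the set of remaining vertices of $H_0$.

While some vertex of $Y$ has no neighbour in some $I_j$, move it to $I_j$. At the end each vertex of $Y$ has a neighbour in every $I_j$, so it has at most $b-1$ neighbours in $Y$. Define
\[
o_j=m-|A_j^*|+|I_j|\qquad\text{and}\qquad P=o_1+\dots+o_q.
\]
By our choices, every $o_j$ is non-negative. We also have $P\le3r\eps s/\theta+h\le\mu s$, and counting sites gives $|B^*|-|Y|=bm+P$.

\begin{claim}\label{claim:Y}
There is a partial packing $\phi$ of $H[Y]$ onto non-special sites of $B^*$ such that $F^*-\phi(Y)$ has an equitable $m$-colouring.
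\end{claim}

\begin{proof}
Suppose first that $(b,P)\ne(2,0)$. Embed $Y$ greedily. If $Y\ne\emptyset$, then $b\ge1$, and each vertex has at least $bm-(b-1)s-\mu s-h>0$ sites available. By Proposition~\ref{prop:star}, the graph $F^*-\phi(Y)$ is $(\eps/4,m)$-sparse and has maximum degree at most $(1+3\gamma)m$. It has $bm+P$ sites, and this number is at most $rm$ and differs from $2m$. So Lemma~\ref{lem:equitable} applies.

Now let $b=2$ and $P=0$. Since $q<r$, every $I_j$ has size at least $t$, so $o_j=0$ forces $|A_j^*|=s$. Hence $|B^*|=n-(r-2)s\ge2s-1$. The complement of $F^*$ has minimum degree at least $|B^*|-s\ge(|B^*|-1)/2$, so it has a Hamilton path. If $|B^*|$ is even, this path has a perfect matching. If $|B^*|$ is odd, it has one after we delete a non-special site $x$ in an odd position.

The graph $H[Y]$ has maximum degree at most one, and $|Y|\equiv|B^*|\pmod2$. So we can map it onto $\floor{|Y|/2}$ matched pairs that contain no special site, together with $x$ if $|Y|$ is odd. The other $m$ matched pairs form the required colouring.
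\end{proof}

Next, embed each $I_j$ greedily onto light sites of $A_j^*$ that are not partners. The embedded neighbours of a vertex of $I_j$ occupy light sites outside $A_j$, and so exclude at most $r\theta's$ sites of $A_j^*$. Thus we obtain a partial packing of all of $H_0$, which leaves $m-o_j$ unused sites in $A_j^*$.

\paragraph{Adding the blocks.}
The colouring from Claim~\ref{claim:Y} has $P$ classes of size $b+1$ and $m-P$ classes of size $b$. Let each larger class \emph{skip} one block, so that $A_j$ is skipped by exactly $o_j$ classes. We will give each class one unused site of $A_j^*$ for every block $A_j$ that it does not skip, keeping it independent in $F$. This turns the classes into $m$ disjoint independent $r$-sets, which receive the copies of $K_r$.

We first complete the at most $\mu s$ classes that contain a special site. Each of them contains exactly one, as the special sites form a clique in $F^*$. If this is a surplus site from $A_j$ and the class does not skip $A_j$, add its partner. The class stays independent, by the definition of $F^*$.

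For each other block $A_l$ that the class needs, we add a light site of $A_l^*$ that is not a partner. To see that this is possible, note that the special site, together with its partner if that was added, has at least $\theta s/2$ common non-neighbours in $A_l$, by Proposition~\ref{prop:blocks}. The other members of the class are light, and exclude at most $r\theta's=\theta s/10$ of these. At most $2\mu s+h$ sites of $A_l$ are heavy, surplus, partners or already used. So a suitable site exists.

The remaining classes consist of light sites of $B$. For $j=1,\dots,q$ in turn, consider the bipartite graph between those that need $A_j$ and the unused sites of $A_j^*$, in which a class is joined to each site that has no neighbour in it. The two parts have the same size, which is at least $s/2$. By Proposition~\ref{prop:blocks}(ii), each class is joined to all but at most $2r\theta s=s/50$ of the sites, and each site is joined to all but at most $2\theta s$ of the classes. So there is a perfect matching, and we add each site to the class it is matched with. This completes the packing.
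\end{proof}

\section{Open problems}\label{sec:open}

Theorem~\ref{thm:main} leaves Conjecture~\ref{conj:BEC} open when both maximum degrees are at least about $n^{1/C}$. The gains in Lemma~\ref{lem:order} are only polynomial in $1/r$, and the dimension of our fixed point problem is polynomial in their reciprocals. So the method needs $n$ to exceed a power of $r$. Optimising the constants would lower $C$, but we do not expect it to reach the case where both degrees are close to $\sqrt n$.

Theorem~\ref{thm:nonext} shows that excluding $K_r$ from $H$ allows a larger maximum degree in $F$. It would be interesting to know how much larger. A disjoint union of copies of $K_{r-1}$ shows that the bound in the following question, which is suggested by Brooks' theorem, would be asymptotically best possible.

\begin{ques}
Let $r\ge4$ and $\eps>0$, and let $n$ be large. Does every $K_r$-free $n$-vertex graph $H$ with $\Delta(H)\le r-1$ pack with every $n$-vertex graph $F$ with $\Delta(F)\le(1-\eps)n/(r-1)$?
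\end{ques}

\begin{thebibliography}{99}
\bibitem{AB} M. Aigner and S. Brandt, \emph{Embedding arbitrary graphs of maximum degree two}, J. London Math. Soc. (2) \textbf{48} (1993), 39--51.
\bibitem{AF} N. Alon and E. Fischer, \emph{2-factors in dense graphs}, Discrete Math. \textbf{152} (1996), 13--23.
\bibitem{AS} N. Alon and J. H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.
\bibitem{BE} B. Bollob\'as and S. E. Eldridge, \emph{Packings of graphs and applications to computational complexity}, J. Combin. Theory Ser. B \textbf{25} (1978), 105--124.
\bibitem{BKN} B. Bollob\'as, A. Kostochka and K. Nakprasit, \emph{Packing $d$-degenerate graphs}, J. Combin. Theory Ser. B \textbf{98} (2008), 85--94.
\bibitem{CK} W. Cames van Batenburg and R. J. Kang, \emph{Packing graphs of bounded codegree}, arXiv:1605.05599.
\bibitem{Cat} P. A. Catlin, \emph{Embedding subgraphs and coloring graphs under extremal degree conditions}, Ph.D. thesis, Ohio State University, 1976.
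\bibitem{Csa} B. Csaba, \emph{On the Bollob\'as--Eldridge conjecture for bipartite graphs}, Combin. Probab. Comput. \textbf{16} (2007), 661--691.
\bibitem{CSS} B. Csaba, A. Shokoufandeh and E. Szemer\'edi, \emph{Proof of a conjecture of Bollob\'as and Eldridge for graphs of maximum degree three}, Combinatorica \textbf{23} (2003), 35--72.
\bibitem{HS} A. Hajnal and E. Szemer\'edi, \emph{Proof of a conjecture of P. Erd\H{o}s}, Combinatorial theory and its applications II, North-Holland, 1970, 601--623.
\bibitem{Hoe} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. \textbf{58} (1963), 13--30.
\bibitem{KKY} H. Kaul, A. Kostochka and G. Yu, \emph{On a graph packing conjecture by Bollob\'as, Eldridge and Catlin}, Combinatorica \textbf{28} (2008), 469--485.
\bibitem{Kun} G. Kun, \emph{The asymptotical version of the Bollob\'as--Catlin--Eldridge conjecture}, abstract of a talk at Random Structures and Algorithms, 2009.
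\bibitem{Lang} R. Lang, \emph{Tiling dense hypergraphs}, preprint, 2023.
\bibitem{LR} S. Letzter and A. Ranganathan, \emph{Exact supported co-degree bounds for Hamilton cycles}, preprint, 2025.
\bibitem{LY} J. Lin and H. Yang, \emph{Packing sufficiently large graphs with one bounded maximum degree}, arXiv:2612.05794.
\bibitem{LMM} R. J. Lipton, E. Markakis and A. Mehta, \emph{Playing large games using simple strategies}, Proc. 4th ACM Conference on Electronic Commerce, 2003, 36--41.
\bibitem{LP} L. Lov\'asz and M. D. Plummer, \emph{Matching theory}, North-Holland, 1986.
\bibitem{MZ} R. Mycroft and C. Z\'arate-Guer\'en, \emph{Positive codegree thresholds for Hamilton cycles in hypergraphs}, preprint, 2025.
\bibitem{Reed} B. Reed, \emph{$\omega$, $\Delta$, and $\chi$}, J. Graph Theory \textbf{27} (1998), 177--212.
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, \emph{A Dirac-type theorem for 3-uniform hypergraphs}, Combin. Probab. Comput. \textbf{15} (2006), 229--251.
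\bibitem{SS} N. Sauer and J. Spencer, \emph{Edge disjoint placement of graphs}, J. Combin. Theory Ser. B \textbf{25} (1978), 295--302.
\end{thebibliography}

\end{document}
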